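\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Po}{\mathcal{P}}
\DeclareMathOperator{\ehr}{\mathsf{ehr}}
\DeclareMathOperator{\rank}{rank}
\newcommand{\defterm}[1]{\textbf{#1}}

\begin{document}

\title{Ehrhart log-concavity of unimodular polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Brunn--Minkowski inequality, with no error term, for the lattice points of polytopes defined by unimodular systems of inequalities. It holds coefficientwise for integer-point generating functions, it allows log-concave weights, and it characterizes unimodularity. It follows that every such polytope has a log-concave Ehrhart series and a log-concave interior Ehrhart series. Thus the conjecture of Ferroni and Higashitani, recently disproved for general IDP polytopes, holds for all flow, transportation and Birkhoff polytopes, and for matroid polytopes obtained by slicing a hypersimplex along a unimodular family. As further applications, the number of contingency tables and the Kostant partition function of type~A are log-concave along every lattice line. This settles the two-point case of a question of Barvinok.
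\end{abstract}

\maketitle

\section{Introduction}

The \defterm{Ehrhart polynomial} of a lattice polytope $P\subset\R^n$ counts the lattice points in its dilates: $\ehr_P(t)=|tP\cap\Z^n|$. Its generating function has the form
\begin{equation}\label{eq:series}
\sum_{t\ge0}\ehr_P(t)z^t=\frac{h^*(P;z)}{(1-z)^{\dim P+1}},
\end{equation}
where the \defterm{$h^*$-polynomial} $h^*(P;z)$ has nonnegative integer coefficients. A central problem of Ehrhart theory is to determine which geometric features of $P$ force these sequences to have a regular shape.

Matroid base polytopes are a leading test case. De Loera, Haws and K\"oppe \cite{DHK} conjectured that their Ehrhart polynomials have positive coefficients and that their $h^*$-vectors are unimodal. Ferroni \cite{FerroniNot} disproved the first conjecture. Hanely, Martin, McGinnis, Miyata, Nasr, Vindas-Mel\'endez and Yin \cite{Paving} then computed the Ehrhart polynomials of all paving matroids, by cutting panhandle matroid polytopes off a hypersimplex. They conjectured that panhandle matroids are Ehrhart positive and proposed $h^*$-vectors as the next object of study. Positivity is now known for panhandle matroids \cite{DMV} and for lattice path matroids \cite{FMP}, and a proof for all positroids appears in \cite{LiShao}. The questions about shape have proved harder. For instance, Fu \cite{Fu} showed only recently that $h^*$-vectors are log-concave in rank two, and that real-rootedness already fails there.

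If the $h^*$-vector is log-concave with no internal zeros, then \eqref{eq:series} gives
\begin{equation}\label{eq:lc}
\ehr_P(t)^2\ge\ehr_P(t-1)\ehr_P(t+1)\qquad(t\ge1).
\end{equation}
Ferroni and Higashitani \cite[Conjecture~1.2]{FH} conjectured that \eqref{eq:lc} holds whenever $P$ has the integer decomposition property (IDP). Ferroni \cite{Shenanigans} has since found counterexamples that are smooth and have regular unimodular flag triangulations, and he showed that the analogous inequality for interior lattice points also fails. So even very strong hypotheses on triangulations do not imply \eqref{eq:lc}.

We show that a hypothesis on the \emph{defining inequalities} does imply it, and much more. Call $R=\{x:Ax\le c\}$ a \defterm{unimodular polytope} if it is bounded, $c$ is integral, and $A$ is an integer matrix whose maximal minors all lie in $\{0,\pm1\}$. We prove that for any finite sets $X,Y\subset\Z^n$,
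\begin{equation}\label{eq:BM}
\tfrac12(X+Y)\subseteq R\quad\Longrightarrow\quad |X|\,|Y|\le|R\cap\Z^n|^2
\end{equation}
(Theorem~\ref{thm:BM}). This is the Brunn--Minkowski inequality with volume replaced by the number of lattice points. It follows from a more general weighted and coefficientwise inequality (Theorem~\ref{thm:transfer}), and it fails for every two-sided system that is not unimodular (Theorem~\ref{thm:converse}). It gives \eqref{eq:lc} and its interior analogue for all unimodular polytopes (Theorem~\ref{thm:ehrhart}).

Here is what was known before. For order polytopes, \eqref{eq:lc} is the log-concavity of the order polynomial \cite{Brenti,CPP}. More generally, when the rows of $A$ have the form $\ee_i-\ee_j$ or $\pm\ee_i$, the lattice points form a distributive lattice and one can round midpoints coordinate by coordinate; see \cite{LamP,KL} for inequalities of this kind. That argument is unavailable for flows in nonplanar graphs. For these, Barvinok \cite{Barvinok} proved an approximate Brunn--Minkowski inequality for the number of contingency tables and asked whether the exact inequality holds. The theory of Lorentzian polynomials \cite{BH} gives exact log-concavity in the root directions $\ee_i-\ee_j$, both for contingency tables \cite{BLP} and for the Kostant partition function \cite{HMMS}. We obtain it in every direction (Corollary~\ref{cor:tables}). The corresponding statement for Littlewood--Richardson coefficients, conjectured by Okounkov, is false \cite{CDW}.

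The proof rests on counting ordered pairs of lattice points by their difference. This idea comes from the enumeration of Eulerian orientations \cite{Schrijver83}. Borb\'enyi and Csikv\'ari \cite{BC} proved that, among all score vectors of an Eulerian graph, the balanced one has the most orientations. Csikv\'ari and Imolay \cite{CI} reproved this by an induction on the square of the count. Theorem~\ref{thm:box} extends their induction from graphs with unit capacities to arbitrary boxes and unimodular matrices. Our other observation is that each coefficient of a product of two integer-point generating functions is such a box count.

We do not settle the unimodality conjecture of \cite{DHK}. Nor do we prove \eqref{eq:lc} for all paving matroids, since most matroid polytopes are not unimodular.

The paper is organized as follows. Section~\ref{sec:prelim} contains background. Section~\ref{sec:box} compares lattice-point counts in translates of a box, and Section~\ref{sec:main} proves the main theorems. Section~\ref{sec:matroids} applies them to paving and panhandle matroids, and Section~\ref{sec:flows} to flows and contingency tables. Section~\ref{sec:open} describes what remains open.

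\section{Background and preliminaries}\label{sec:prelim}

We write $\N=\{0,1,2,\dots\}$. Inequalities between vectors are coordinatewise. For a vector $v$ and an index set $S$, put $v(S)=\sum_{i\in S}v_i$. We write $v^+$ and $v^-$ for the positive and negative parts of $v$, so that $v=v^+-v^-$ and $|v|=v^++v^-$.

\subsection{Log-concavity and generating functions}

A nonnegative sequence $w$ is \defterm{log-concave} if $w(j)^2\ge w(j-1)w(j+1)$ for all $j$. It has \defterm{no internal zeros} if its support is an interval. A \defterm{weight} is a sequence $w\colon\Z\to\R_{\ge0}$ that has both properties and vanishes on the negative integers. The \defterm{trivial weight} is the indicator function of $\N$.

For a finite set $X\subset\Z^n$, let $\sigma_X=\sum_{x\in X}y^x$, where $y^x=y_1^{x_1}\cdots y_n^{x_n}$. For a bounded set $P\subset\R^n$ we abbreviate $\sigma_{P\cap\Z^n}$ to $\sigma_P$. We write $F\preceq G$ if $G-F$ has nonnegative coefficients. The relative interior of a polytope $P$ is denoted by $P^\circ$.

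\subsection{Unimodular matrices}

\begin{definition}
A matrix $A\in\Z^{m\times n}$ of rank $n$ is \defterm{unimodular} if all its $n\times n$ minors lie in $\{0,\pm1\}$. A \defterm{circuit} of $A$ is a nonzero vector $\gamma\in\R^m$ with $\gamma^TA=0$ whose support is minimal under inclusion.
\end{definition}

A matrix is \defterm{totally unimodular} if its minors of every size lie in $\{0,\pm1\}$. If it has rank $n$, it is then unimodular. Both properties survive repeating or negating rows, and total unimodularity survives appending unit rows. See \cite[Chapter~19]{TLIP} for examples.

\begin{lemma}\label{lem:integral}
If $A$ is unimodular and $b\in\Z^m$, then every vertex of $\{x\in\R^n:Ax\le b\}$ is integral. In particular, this polyhedron contains a lattice point if it is nonempty.
\end{lemma}

\begin{proof}
A vertex solves $n$ independent equations taken from the system, so it is integral by Cramer's rule. A nonempty polyhedron has a vertex when $A$ has rank $n$.
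\end{proof}

We also use the standard fact that every $\gamma$ with $\gamma^TA=0$ is a \defterm{conformal sum} of circuits. This means that $\gamma=\sum_k\gamma^{(k)}$ with each $\gamma^{(k)}$ a circuit and $|\gamma|=\sum_k|\gamma^{(k)}|$.

\subsection{Matroid base polytopes}

Let $M$ be a matroid of rank $r$ on $E$. Its \defterm{base polytope} $\Po_M$ is the convex hull of the indicator vectors of its bases. By Edmonds' theorem \cite[Chapter~40]{CO},
\begin{equation}\label{eq:base}
\Po_M=\{x\in[0,1]^E:\ x(E)=r,\ \ x(F)\le\rank(F)\text{ for all }F\in\F\},
\end{equation}
where $\F$ is the family of dependent proper flats. We call any family $\F$ for which \eqref{eq:base} holds a \defterm{slicing family} of $M$. A matroid is \defterm{paving} if all sets of size $r-1$ are independent. In that case the hyperplanes of size at least $r$ form a slicing family. The \defterm{panhandle matroid} with parameters $r\le s<n$ has ground set $\{1,\dots,n\}$, and the single set $\{s+1,\dots,n\}$ is a slicing family for it \cite[Section~4]{Paving}.

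\section{Lattice points in boxes}\label{sec:box}

Throughout this section $A\in\Z^{m\times n}$ has rank $n$. For $l,u\in\Z^m$, define
\[
\nu(l,u)=\#\{x\in\Z^n:\ l\le Ax\le u\}.
\]
This number is finite because $A$ is injective. The box $[l,u]$ has \defterm{width} $u-l$ and center $(l+u)/2$.

\begin{lemma}\label{lem:feasible}
Let $A$ be unimodular and $l\le u$. Then $\nu(l,u)>0$ if and only if
\begin{equation}\label{eq:feasible}
|\gamma\cdot(l+u)|\le|\gamma|\cdot(u-l)
\end{equation}
for every circuit $\gamma$ of $A$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:integral} to the rows of $A$ and $-A$. It shows that $\nu(l,u)>0$ exactly when the real box $[l,u]$ meets the column space of $A$. By the separation theorem, this happens exactly when every $\gamma$ with $\gamma^TA=0$ vanishes somewhere on the box. The values of $\gamma$ on the box form an interval with midpoint $\gamma\cdot(l+u)/2$ and length $|\gamma|\cdot(u-l)$. So $\gamma$ vanishes somewhere on the box if and only if \eqref{eq:feasible} holds. Finally, \eqref{eq:feasible} passes from circuits to their conformal sums by the triangle inequality.
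\end{proof}

\begin{lemma}\label{lem:pairs}
For all $l,u\in\Z^m$,
\[
\nu(l,u)\bigl(\nu(l,u)-1\bigr)=\sum_{v\in\Z^n\setminus\{0\}}\nu\bigl(l+(Av)^-,\ u-(Av)^+\bigr).
\]
\end{lemma}

\begin{proof}
The left side counts the pairs $(x,x+v)$ with $v\ne0$ such that $Ax$ and $Ax+Av$ both lie in $[l,u]$. For fixed $v$, these two conditions together say that $l+(Av)^-\le Ax\le u-(Av)^+$.
\end{proof}

The next result says that a box gains lattice points when its center moves toward the column space of $A$, provided that distance is measured by all circuits at once.

\begin{theorem}\label{thm:box}
Let $A$ be unimodular, and let $l,u,l',u'\in\Z^m$ satisfy
\begin{equation}\label{eq:closer}
u-l=u'-l'\qquad\text{and}\qquad|\gamma\cdot(l'+u')|\le|\gamma\cdot(l+u)|\quad\text{for every circuit }\gamma.
\end{equation}
Then $\nu(l,u)\le\nu(l',u')$.
\end{theorem}

\begin{proof}
If the common width has a negative coordinate, both counts are zero. For nonnegative widths we use strong induction on $\sum_i(u_i-l_i)$. Put $N=\nu(l,u)$ and $N'=\nu(l',u')$. We may assume that $N\ge1$. Then $N'\ge1$, by Lemma~\ref{lem:feasible} and \eqref{eq:closer}.

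Fix $v\in\Z^n\setminus\{0\}$, and consider the boxes
\[
[\,l+(Av)^-,\ u-(Av)^+\,]\qquad\text{and}\qquad[\,l'+(Av)^-,\ u'-(Av)^+\,].
\]
Both have width $u-l-|Av|$. The sums of their endpoints are $l+u-Av$ and $l'+u'-Av$. Since $\gamma\cdot Av=0$ for every circuit $\gamma$, the two boxes again satisfy \eqref{eq:closer}. Since $Av\ne0$, their width has a smaller coordinate sum than before. Hence the first box has at most as many lattice points as the second, either by induction or because both are empty.

Summing over $v$ and applying Lemma~\ref{lem:pairs} to both sides gives
\[
N(N-1)\le N'(N'-1).
\]
The function $z(z-1)$ is strictly increasing for $z\ge1$. Since $N,N'\ge1$, we conclude that $N\le N'$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\subsection{A transfer inequality}

Let $A\in\Z^{m\times n}$ be unimodular, and fix weights $w_1,\dots,w_m$. For $b\in\Z^m$, define the formal series
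\[
Z_b=\sum_{x\in\Z^n}y^x\prod_{i=1}^m w_i\bigl(b_i-(Ax)_i\bigr).
\]
With trivial weights, $Z_b$ is the generating function of the lattice points in $\{x:Ax\le b\}$. The product $Z_bZ_{b'}$ is always defined, because its coefficient of $y^s$ involves only the finitely many $x$ with $As-b'\le Ax\le b$.

\begin{theorem}\label{thm:transfer}
Let $b,b',c,c'\in\Z^m$ satisfy $b+b'=c+c'$. Suppose that
\[
|\gamma\cdot(c-c')|\le|\gamma\cdot(b-b')|\qquad\text{for every circuit }\gamma\text{ of }A.
\]
Then $Z_bZ_{b'}\preceq Z_cZ_{c'}$. In particular, $Z_bZ_{b'}\preceq Z_c^2$ whenever $b+b'=2c$.
\end{theorem}

\begin{proof}
Fix $s\in\Z^n$ and put $p=b+b'-As=c+c'-As$. If $p$ has a negative coordinate, then $y^s$ has coefficient zero in both products. So assume that $p\ge0$.

Define $g_i(j)=w_i(j)\,w_i(p_i-j)$. Since $b'-A(s-x)=p-(b-Ax)$, we have
\begin{equation}\label{eq:coefficient}
[y^s]\,Z_bZ_{b'}=\sum_{x\in\Z^n}\prod_{i=1}^m g_i\bigl(b_i-(Ax)_i\bigr).
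\end{equation}
The sequence $g_i$ is supported in $[0,p_i]$ and is symmetric about $p_i/2$. It is log-concave with no internal zeros, so it is weakly increasing up to $p_i/2$. Therefore
\[
g_i(j)=\sum_{k=0}^{\lfloor p_i/2\rfloor}\alpha_{ik}\,\mathbf 1[\,k\le j\le p_i-k\,],
\qquad\text{where }\alpha_{ik}=g_i(k)-g_i(k-1)\ge0.
\]
Substituting this into \eqref{eq:coefficient} gives
\[
[y^s]\,Z_bZ_{b'}=\sum_{\substack{k\in\N^m\\2k\le p}}\Bigl(\prod_{i=1}^m\alpha_{ik_i}\Bigr)\,\nu(b-p+k,\ b-k).
\]
The numbers $\alpha_{ik}$ depend only on $p$ and the weights. So the same formula, with $c$ in place of $b$, computes $[y^s]\,Z_cZ_{c'}$.

For each $k$, the boxes $[b-p+k,\,b-k]$ and $[c-p+k,\,c-k]$ both have width $p-2k$. The sums of their endpoints are
\[
2b-p=(b-b')+As\qquad\text{and}\qquad 2c-p=(c-c')+As.
\]
Circuits vanish on $As$, so the hypothesis gives \eqref{eq:closer}. Theorem~\ref{thm:box} now compares the two sums term by term.
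\end{proof}

When $Z_b$ has finitely many terms, we write $Z_b(1)$ for the sum of its coefficients.

\begin{corollary}\label{cor:lines}
Let $b,v\in\Z^m$, and suppose that each $Z_{b+jv}$ has finitely many terms. Then the sequence $Z_{b+jv}(1)$, $j\in\Z$, is log-concave with no internal zeros.
\end{corollary}

\begin{proof}
Log-concavity follows from Theorem~\ref{thm:transfer}. The value $Z_{b+jv}(1)$ is positive exactly when some $x\in\Z^n$ places each coordinate of $b+jv-Ax$ in the support of the corresponding weight. These supports are intervals, so this is a unimodular system of inequalities. By Lemma~\ref{lem:integral} it is solvable over $\Z$ if and only if it is solvable over $\R$. The set of $j$ for which it is solvable over $\R$ is convex.
\end{proof}

\subsection{The Brunn--Minkowski inequality and its converse}

\begin{theorem}\label{thm:BM}
Let $R\subset\R^n$ be a unimodular polytope, and let $X,Y\subset\Z^n$ be finite sets with $X+Y\subseteq2R$. Then
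\[
\sigma_X\sigma_Y\preceq\sigma_R^2.
\]
In particular, \eqref{eq:BM} holds.
\end{theorem}

\begin{proof}
We may assume that $X$ and $Y$ are nonempty. Write $R=\{x:Ax\le c\}$ and use trivial weights. Set $b_i=\max_{x\in X}(Ax)_i$ and $b'=2c-b$. Then $Ax\le b$ for all $x\in X$.

Given $x'\in Y$ and an index $i$, choose $x\in X$ with $(Ax)_i=b_i$. Since $x+x'\in2R$, we get $(Ax')_i\le2c_i-b_i$. Thus $Ax'\le b'$ for all $x'\in Y$. Theorem~\ref{thm:transfer} gives $\sigma_X\sigma_Y\preceq Z_bZ_{b'}\preceq Z_c^2=\sigma_R^2$.
\end{proof}

\begin{theorem}\label{thm:converse}
For $A\in\Z^{m\times n}$ of rank $n$, the following are equivalent.
\begin{enumerate}
\item $A$ is unimodular.
\item $\nu(l,u)\,\nu(l',u')\le\nu(l'',u'')^2$ for all integer vectors with $l+l'=2l''$ and $u+u'=2u''$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (1) holds, apply Theorem~\ref{thm:transfer} with trivial weights to the rows of $A$ and $-A$.

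Suppose instead that some $n$ rows of $A$ form a matrix $B$ with $|\det B|\ge2$. Then some unit vector $\ee_i$ lies outside $B\Z^n$. Let $q\ge2$ be the least positive integer with $q\ee_i\in B\Z^n$. For $0\le k\le2q-2$, impose the conditions $0\le Bx\le k\ee_i$. Give the remaining rows fixed integer bounds, wide enough to be redundant for all these $k$. The resulting boxes depend affinely on $k$, and the $k$th box has $\lfloor k/q\rfloor+1$ lattice points. For $k=0,\ q-1,\ 2q-2$ the counts are $1,1,2$, which violates (2).
\end{proof}

\subsection{Ehrhart series}

\begin{theorem}\label{thm:ehrhart}
Let $P$ be a nonempty unimodular polytope. Then
\[
\sigma_{(t-1)P}\,\sigma_{(t+1)P}\preceq\sigma_{tP}^2\quad(t\ge1),
\qquad
\sigma_{(t-1)P^\circ}\,\sigma_{(t+1)P^\circ}\preceq\sigma_{tP^\circ}^2\quad(t\ge2).
\]
Consequently the sequences $(\ehr_P(t))_{t\ge0}$ and $(|\ehr_P(-t)|)_{t\ge1}$ are log-concave with no internal zeros.
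\end{theorem}

\begin{proof}
Write $P=\{x:Ax\le b\}$ and use trivial weights. Since $P$ is bounded, $\sigma_{tP}=Z_{tb}$ for all $t\ge0$. Let $\delta\in\{0,1\}^m$ be the indicator vector of the inequalities that are not identically tight on $P$. A point of $tP$ is in the relative interior exactly when all of these inequalities are strict. Hence $\sigma_{tP^\circ}=Z_{tb-\delta}$ for $t\ge1$.

Both right-hand sides are affine in $t$, so Theorem~\ref{thm:transfer} and Corollary~\ref{cor:lines} apply. By Lemma~\ref{lem:integral}, $P$ is a lattice polytope. Ehrhart--Macdonald reciprocity then identifies $|\ehr_P(-t)|$ with $|tP^\circ\cap\Z^n|$.
\end{proof}

\section{Application: paving and panhandle matroids}\label{sec:matroids}

A family of subsets of $E$ is \defterm{laminar} if any two members are nested or disjoint. It is \defterm{cross-free} if any two members are nested, are disjoint, or have union $E$.

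\begin{theorem}\label{thm:matroid}
Suppose that $M$ has a slicing family that is either a union of two cross-free families or a family of intervals in some cyclic order on $E$. Then the following hold.
\begin{enumerate}
\item The Ehrhart series and the interior Ehrhart series of $\Po_M$ are log-concave, and the coefficientwise inequalities of Theorem~\ref{thm:ehrhart} hold.
\item Let $M',M''$ be any matroids on $E$ with $\rank_{M'}(S)+\rank_{M''}(S)\le2\rank_M(S)$ for all $S\subseteq E$, with equality for $S=E$. Then their basis generating polynomials satisfy
\[
\sigma_{\Po_{M'}}\,\sigma_{\Po_{M''}}\preceq\sigma_{\Po_M}^2.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Fix $e\in E$. Using $x(E)=r$, rewrite each inequality of \eqref{eq:base} whose set $F$ contains $e$ as a lower bound on $x(E\setminus F)$. This turns a cross-free family into a laminar one, and it turns cyclic intervals into intervals of a linear order. Now adjoin $E$ and the singletons.

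The incidence matrix of a union of two laminar families is totally unimodular \cite[Chapter~41]{CO}. So is the incidence matrix of a family of intervals \cite[Chapter~19]{TLIP}. Hence $\Po_M$ is a unimodular polytope, and (1) follows from Theorem~\ref{thm:ehrhart}.

The hypothesis of (2) gives $\Po_{M'}+\Po_{M''}\subseteq2\Po_M$, so (2) follows from Theorem~\ref{thm:BM}.
\end{proof}

The theorem applies to panhandle matroids and to all positroids, whose polytopes are cut out by cyclic intervals \cite{ARW}. These cases are also within reach of the rounding methods mentioned in the introduction. Families with two cross-free parts give paving matroids outside this class.

\begin{example}
Let $G$ be a simple bipartite graph with edge set $E$, and let $3\le r\le|E|$. Assume that no vertex meets every edge. Two vertex stars share at most one edge, so the stars of size at least $r$ are the dependent hyperplanes of a paving matroid of rank $r$. The stars on each side of $G$ are pairwise disjoint, so Theorem~\ref{thm:matroid} applies.

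For $G=K_{q,q}$ with $q\ge3$ and $r=3$, this is the matroid of the rows and columns of a $q\times q$ grid. It is not a positroid. If it were, its rows and columns would be cyclic intervals. The column through an interior element of a row would then contain a second element of that row, which is impossible.
\end{example}

By \cite[Section~5]{Paving}, the Ehrhart polynomial of a paving matroid depends only on its size, its rank, and the sizes of its hyperplanes. The numerical conclusions of Theorem~\ref{thm:matroid}(1) therefore extend to every paving matroid that shares these data with one covered by the theorem.

\section{Application: flows and contingency tables}\label{sec:flows}

Let $G=(V,E)$ be a finite directed graph with a weight $w_e$ on each edge. For $f\in\Z^E$, the \defterm{netflow} $\partial f\in\Z^V$ records outflow minus inflow at each vertex. For $\beta\in\Z^V$, put
\[
K_G(\beta)=\sum_{f\in\N^E:\ \partial f=\beta}\ y^f\prod_{e\in E}w_e(f_e).
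\]
Upper and lower capacities can be built into the weights.

\begin{theorem}\label{thm:flows}
Let $\beta_1,\beta_2,\beta_3,\beta_4\in\Z^V$ satisfy $\beta_1+\beta_2=\beta_3+\beta_4$. Suppose that
\[
|\beta_3(S)-\beta_4(S)|\le|\beta_1(S)-\beta_2(S)|\qquad\text{for all }S\subseteq V.
\]
Then $K_G(\beta_1)K_G(\beta_2)\preceq K_G(\beta_3)K_G(\beta_4)$.
\end{theorem}

\begin{proof}
We may assume that $\beta_1$ and $\beta_2$ sum to zero on each component of $G$, since otherwise the left side vanishes. The hypotheses then force the same for $\beta_3$ and $\beta_4$. Choose $b,b',c\in\Z^E$ with netflows $\beta_1,\beta_2,\beta_3$. Then $c'=b+b'-c$ has netflow $\beta_4$.

Let $A$ be the matrix whose columns are the signed fundamental cycles of a spanning forest. It is totally unimodular, and its columns form a basis of the lattice of integer circulations. (If $G$ is a forest, then $A$ has no columns, and all the preceding arguments apply with $\Z^0=\{0\}$.) The integer vectors with netflow $\beta_1$ are exactly the vectors $b-Ax$ with $x$ integral, and likewise for the other three netflows.

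Each circuit of $A$ is a multiple of the signed indicator vector $\gamma$ of a cut $(S,V\setminus S)$, and $\gamma\cdot f=\partial f(S)$ for all $f$. So the hypothesis of Theorem~\ref{thm:transfer} holds. Finally, $s\mapsto b+b'-As$ is injective, and it identifies the coefficients of $Z_bZ_{b'}$ and $Z_cZ_{c'}$ with those of the two products of flow series.
\end{proof}

\begin{corollary}
For every $\beta\in\Z^V$ and all distinct $i,j,k\in V$,
\[
K_G(\beta)\,K_G(\beta+\ee_i+\ee_j-2\ee_k)\preceq K_G(\beta+\ee_i-\ee_k)\,K_G(\beta+\ee_j-\ee_k).
\]
\end{corollary}

\begin{proof}
The vector $\ee_i-\ee_j$ sums to zero on $S$ unless $S$ contains exactly one of $i$ and $j$. In that case $\ee_i-\ee_j$ and $\ee_i+\ee_j-2\ee_k$ both sum to $\pm1$ on $S$. Now apply Theorem~\ref{thm:flows}.
\end{proof}

Given a nonnegative matrix $W=(W_{ij})$, let $T(R,C;W)$ be the sum of $\prod_{i,j}W_{ij}^{D_{ij}}$ over all nonnegative integer matrices $D$ with row sums $R$ and column sums $C$. When all $W_{ij}=1$, this is the number of \defterm{contingency tables} with margins $(R,C)$. The \defterm{Kostant partition function} $K(\mu)$ of type $A_{n-1}$ counts the ways to write $\mu\in\Z^n$ as a nonnegative integer combination of the vectors $\ee_i-\ee_j$ with $i<j$.

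\begin{corollary}\label{cor:tables}
Let $0<\alpha<1$.
\begin{enumerate}
\item If $(R,C)=\alpha(R_1,C_1)+(1-\alpha)(R_2,C_2)$ and all three pairs are integral, then
\[
T(R,C;W)\ge T(R_1,C_1;W)^{\alpha}\,T(R_2,C_2;W)^{1-\alpha}.
\]
The same holds if integer upper and lower bounds are imposed on the entries of $D$.
\item If $\mu=\alpha\mu_1+(1-\alpha)\mu_2$ and all three vectors are integral, then
\[
K(\mu)\ge K(\mu_1)^\alpha K(\mu_2)^{1-\alpha}.
\]
\item Every flow polytope with integer netflows and capacities has a log-concave Ehrhart series. In particular, the number of $n\times n$ nonnegative integer matrices with all line sums equal to $t$ is log-concave in $t$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), orient the complete bipartite graph from rows to columns. Give edge $ij$ the weight $k\mapsto W_{ij}^k$, restricted to the permitted interval. For (2), use trivial weights on the complete graph, with edges $i\to j$ for $i<j$.

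In both cases we may assume that the right side is positive and that the two endpoint netflows are distinct. The three netflows then lie on a lattice line $\beta+j\eta$, where $\beta$ and $\eta$ are integral and have coordinate sum zero. Choose $b,v\in\Z^E$ with $\partial b=\beta$ and $\partial v=\eta$. With $A$ as in the proof of Theorem~\ref{thm:flows}, the counts along this line are $Z_{b+jv}(1)$. By Corollary~\ref{cor:lines}, their logarithm is concave in $j$ between the two endpoints.

For (3), the incidence matrix of a directed graph is totally unimodular, so Theorem~\ref{thm:ehrhart} applies.
\end{proof}

\section{Toward arbitrary matroids}\label{sec:open}

Barvinok's question \cite{Barvinok} allows convex combinations of any number of margins. Corollary~\ref{cor:tables} treats two. Our argument uses the symmetry of $w(j)w(p-j)$ about $p/2$, and we do not know how to extend it to three or more factors.

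For matroids, the obstacle is Lemma~\ref{lem:feasible}, which is the only place where the proof of Theorem~\ref{thm:box} uses unimodularity. The incidence matrix of all flats is usually not unimodular, so Theorem~\ref{thm:converse} rules out an inequality for arbitrary right-hand sides. It does not rule out one for submodular right-hand sides, and we propose the following.

\begin{conjecture}
Inequality \eqref{eq:BM} holds whenever $R$ is a lattice generalized permutohedron. In particular, every matroid base polytope has a log-concave Ehrhart series.
\end{conjecture}

\end{document}
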